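\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Zero-Error Group Testing: \\ Optimal Decoding Time and Near-Optimal Explicit Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Group testing seeks to find at most $k$ defective items among $n$ using pooled tests, each of which reveals whether its pool contains a defective. In this paper, we study the non-adaptive zero-error (for-all) problem, in which one design must work for every defective set. This takes $\Omega(k^2\log_k n)$ tests when $k\le\sqrt n$. The known decoders for near-optimal designs also take time at least quadratic in $k$, and it has been suggested that this is unavoidable. We show that (i) a deterministic decoder can recover every defective set in worst-case time $O(k\log n)$, which is optimal, while using the best known number of tests, $O(k^2\min\{\log n,(\log_k n)^2\})$; and (ii) there is a strongly explicit design with $k^{2+o(1)}\log n$ tests and $k\poly(\log n)$ decoding time. The first result uses a random design and precomputed tables of polynomial size. The second uses neither, and improves on earlier strongly explicit designs, which need roughly $k^3\log n$ tests or have a superlinear dependence on $\log n$. We also extend the first result to adversarial noise and to size-constrained tests.
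\end{abstract}

\section{Introduction}

A group testing scheme locates a small set $\cS$ of defective items in a population of size $n$ by testing pools of items. The problem has applications in screening, communication, and data streams; see \cite{Ald19} for a survey. Three basic measures of a scheme are its number of tests, its decoding time, and how explicitly its design can be described.

Splitting algorithms \cite{CN20,PS20} attain $O(k\log n)$ tests and decoding time when a small error probability is allowed, and Price, Scarlett, and Tan \cite{PST} extended them to sparsity-constrained and noisy tests. Requiring zero error raises the number of tests by a factor of almost $k$. In this paper, we show that it need not raise the decoding time by more than a constant factor. We also show that all randomness can be removed at a small further cost.

\subsection{Problem Setup}

The items are labeled by $[n]=\{1,\dots,n\}$, and the defective set $\cS\subseteq[n]$ satisfies $|\cS|\le k$. A non-adaptive \emph{design} consists of $T$ tests $X^{(1)},\dots,X^{(T)}\in\{0,1\}^n$, with outcomes
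\begin{align}
Y^{(i)}=\bigvee_{j\in\cS}X^{(i)}_j .
\end{align}
We require the \emph{for-all} guarantee: once the design is fixed, a deterministic decoder must output $\cS$ for every $\cS$ of size at most $k$. Decoding times are worst-case over $\cS$.

A design is \emph{$k$-disjunct} if, for every item $x$ and every set of at most $k$ other items, some test contains $x$ and none of those items. In such a design, an item is defective if and only if all of its tests are positive. A design is \emph{strongly explicit} if any entry $X^{(i)}_j$ can be computed deterministically in $\poly(k,\log n)$ time.

\textbf{Notation.} We write $m=\log_2 n$ and $K=2k$, and identify the items with $\F_2^m$ when convenient. Implied constants are absolute unless stated otherwise.

\subsubsection{Noisy and Size-Constrained Settings}

Under \emph{adversarial noise}, up to $e$ outcomes are flipped, in either direction, by an adversary who knows $\cS$, the design, and the decoder. With \emph{$\rho$-sized tests}, no test may contain more than $\rho$ items. We treat these two variants separately.

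\subsubsection{Mathematical and Computational Assumptions}

We use the same word-RAM model as \cite{PST}: arithmetic on $O(\log n)$-bit integers, a memory access, and a lookup of one test outcome each take $O(1)$ time. The decoder chooses which outcomes to look up, so its running time can be less than $T$. Data that depend only on the design may be prepared in advance, and we state their size.

We assume that $n$, $k$, and $\rho$ are powers of two, which affects only constant factors, and that $2\le k\le\sqrt n$. For larger $k$, $\Omega(n)$ tests are necessary. In that case, testing every dyadic interval of items uses fewer than $2n$ tests and permits decoding in time $O(k\log\frac{2n}{k})$.

\subsection{Related Work}

Table \ref{tab:summary} lists the most relevant results. The for-all guarantee requires $\Omega(k^2\log_k n)$ tests \cite{DR82,Rus94}. The best known upper bound is $O(T_*)$, where
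\begin{align}
T_*=k^2\min\big\{\log n,(\log_k n)^2\big\}.
\end{align}
The second term comes from the Reed--Solomon design of Kautz and Singleton \cite{KS64}. The first is attained by random designs, and by the $\poly(n)$-time construction of Porat and Rothschild \cite{PR11}, which places each item in $O(k\log n)$ tests.

\emph{Decoding time.} Indyk, Ngo, and Rudra \cite{INR10} combined $O(k^2\log n)$ tests with $\poly(k\log n)$ decoding time. After improvements in \cite{NPR11}, Cheraghchi and Nakos \cite{CN20} reached $O(T_*+k\log^2 n)$ time. These decoders form a short list of candidates and check each candidate against a disjunct design. A remark in \cite[Sec.~3.2]{CN20} asks whether time subquadratic in $k$ is possible. It observes that almost every item of a disjunct design lies in at least $k$ tests, and regards this as strong evidence for a negative answer. We show that the answer is positive.

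\emph{Explicitness.} The Kautz--Singleton design is strongly explicit, but its size is nearly quadratic in $\log n$. Algebraic-geometry codes give roughly $k^3\log n$ tests, and Hermitian codes give roughly $(k^2\log n)^{5/4}$; see \cite{Che13}. We are not aware of an earlier strongly explicit design with $k^{2+o(1)}\log n$ tests. The analogous exponent for balanced binary codes is due to Ta-Shma \cite{TS17}; see also \cite{CC26,HMZ26}. Those codewords have density close to $1/2$, so they do not directly give disjunct designs.

\emph{Other settings.} With $\rho$-sized tests, \cite{IKO20} shows that $\Omega(kn/\rho)$ tests are needed when $\rho>k+1$, and attains this order in a range of parameters with $\poly(k)+O(T)$ decoding time. Under adversarial noise, the fast decoders of \cite{CN20} handle false positives or false negatives, but not both at once. For the small-error problem, work following \cite{PST} includes \cite{GW23,LM24,WGG24}, and explicit designs were recently studied in \cite{TrS26}. These last four works do not give the for-all guarantee.

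\begin{table}[t]
\centering
\small
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Number of tests & Decoding time & Construction\\
\hline\hline
Lower bounds & $\Omega(k^2\log_k n)$ & $\Omega(k\log n)$ & --\\
Kautz--Singleton \cite{KS64} & $O(k^2(\log_k n)^2)$ & $\poly(k\log n)$ & Strongly explicit\\
Porat--Rothschild \cite{PR11} & $O(k^2\log n)$ & $\Omega(n)$ & $\poly(n)$ time\\
Indyk \emph{et al.} \cite{INR10} & $O(k^2\log n)$ & $\poly(k\log n)$ & Randomized\\
Cheraghchi--Nakos \cite{CN20} & $O(T_*)$ & $O(T_*+k\log^2 n)$ & Randomized\\
\hline
Theorem \ref{thm:main} & $O(T_*)$ & $O(k\log n)$ & Randomized\\
Theorem \ref{thm:explicit} & $k^{2+o(1)}\log n$ & $k\poly(\log n)$ & Strongly explicit\\
\hline
\end{tabular}
\caption{Noiseless non-adaptive results under the for-all guarantee, for $k\le\sqrt n$. A randomized construction yields, with high probability, one design that works for all defective sets. The time shown for \cite{KS64} uses list recovery of Reed--Solomon codes.}
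\label{tab:summary}
\end{table}

\subsection{Overview of the Approach}

Binary splitting \cite{CN20,PS20} yields a list $\cC\supseteq\cS$ of $O(k)$ candidates in $O(k\log n)$ time. The expensive step is to decide which candidates are defective. If a candidate has a test containing no other candidate, then that test decides its status. However, a positive outcome does not reveal whether the test is of this kind. The decoder must establish this from the design, and it cannot afford to compare all pairs of candidates.

We repeatedly halve the number of undecided candidates. When about $u$ remain, we spend $O(k/u)$ time on each. We first hash all items into $O(u)$ groups, so that a typical undecided candidate shares its group with only $O(k/u)$ other candidates. We then count its overlaps with just those candidates, which certifies that it has a test to itself. An attempt of this kind takes $O(k)$ time and fails with probability $2^{-\Omega(k)}$. There are only $2^{O(k\log n)}$ possible histories, so no defective set can cause more than $O(\log n)$ failures over the entire run.

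The tests at each scale play the role of a selector \cite{DGV05}, and iterative halving is familiar from sparse recovery \cite{GSTV07}. The new steps are the fast certification and the joint bound on failures across scales.

\subsection{Summary of Results}

Our results, stated formally in Theorems \ref{thm:main}, \ref{thm:explicit}, \ref{thm:noise}, and \ref{thm:size}, are as follows.
\begin{itemize}
\item \textbf{Optimal decoding time:} With $O(T_*)$ tests, every defective set can be recovered in time $O(k\log n)$. When $k=n^{\Omega(1)}$, both the number of tests and the decoding time are optimal up to constant factors.
\item \textbf{Strongly explicit design:} There is a strongly explicit design with $k^{2+o(1)}\log n$ tests and $k\poly(\log n)$ decoding time. The $o(1)$ term depends only on $k$.
\item \textbf{Adversarial noise:} Any $e$ flipped outcomes can be tolerated using $O(k(k+e)\log n)$ tests and $O(k(e+1)\log n)$ time. This time is optimal up to a factor of $O(\log n)$.
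\item \textbf{Size-constrained tests:} In a broad range of parameters, $O(kn/\rho)$ tests suffice with the optimal decoding time $O(n/\rho+k\log n)$.
\end{itemize}
We do not close the gap of up to $\log k$ between $T_*$ and the lower bound on the number of tests. The constants, and the exponent in $\poly(\log n)$, are large and have not been optimized.

\section{Algorithm with Optimal Decoding Time}\label{sec:main}

The main differences from the decoders of \cite{INR10,NPR11,CN20} are the following:
\begin{itemize}
\item Only $\ell$ candidates, for a small parameter $\ell$, are checked against a disjunct design. The others are decided using far fewer tests each.
\item The decoder uses the candidate list to choose which outcomes to read. The tests themselves remain non-adaptive.
\end{itemize}

\subsection{Description of the Algorithm}

Let $\ell\le k$ be a power of two, and let $C=2^{64}$. The first stage uses a tree with levels $0,\dots,2m$. For $l\le m$, a node at level $l$ is the set of items with a given $l$-bit prefix. Each node at a level $l\in\{m,\dots,2m-1\}$ has one child, consisting of the same single item.

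The second stage has \emph{scales} $u\in\{K,K/2,\dots,2\ell\}$, each with $4m$ \emph{rounds}. Algorithms \ref{alg:test} and \ref{alg:decode} give the details. All random choices are uniform and independent.

\begin{algorithm}[t]
\caption{Testing procedure}\label{alg:test}
\begin{algorithmic}[1]
\REQUIRE Parameters $n$, $k$, and $\ell$
\FOR{$l=1,\dots,2m$}
\STATE Form $32k$ tests, and place each node at level $l$ in one of them at random.
\ENDFOR
\FOR{each scale $u$ and each of its $4m$ rounds}
\STATE Set $s=K/u$. Draw random maps $g:[n]\to[Cu]$ and $f_1,\dots,f_s:[n]\to[Cs]$.
\STATE For each $(i,a,\beta)\in[s]\times[Cu]\times[Cs]$, form the test $\{x:g(x)=a,\ f_i(x)=\beta\}$.
\STATE For each pair $x\ne y$, store the number $\omega(x,y)$ of tests in this round containing both.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{Decoding procedure}\label{alg:decode}
\begin{algorithmic}[1]
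\REQUIRE The stored design and tables, and access to the outcomes
\STATE Keep the root. Working down the tree, keep a node if its parent is kept and its test is positive.
\STATE Let $\cC$ be the set of items kept at level $2m$. Set $\cV=\cC$ and $\cD=\emptyset$.
\FOR{$u=K,K/2,\dots,2\ell$}
\WHILE{$|\cV|>u/2$}
\STATE Take the next round of scale $u$, and set $\cV'=\{x\in\cV: g(x)\ne g(y)\text{ for all }y\in\cV\setminus\{x\}\}$.
\IF{$|\cV'|\ge\frac78|\cV|$}
\STATE Call $x\in\cV'$ \emph{certified} if $\sum_{y\in\cC\setminus\{x\}:\,g(y)=g(x)}\omega(x,y)<s$.
\IF{at least $|\cV|/2$ items are certified}
\STATE Add to $\cD$ each certified item whose $s$ tests in this round are all positive.
\STATE Remove all certified items from $\cV$.
\ENDIF
\ENDIF
\ENDWHILE
\ENDFOR
\STATE Return $(\cD,\cV)$.
\end{algorithmic}
\end{algorithm}

\subsection{Algorithmic Guarantees}

\begin{theorem}\label{thm:reduce}
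For any power of two $\ell\le k$, Algorithm \ref{alg:test} uses $O\big(\frac{k^2}{\ell}\log n\big)$ tests and $O(n^2\log^2 n)$ words of storage. With probability $1-O(n^{-2})$ over the design, the following hold simultaneously for all $\cS$ with $|\cS|\le k$:
\begin{itemize}
\item Algorithm \ref{alg:decode} returns sets satisfying $\cD\subseteq\cS\subseteq\cD\cup\cV$ and $|\cV|\le\ell$;
\item Its running time is $O(k\log n)$.
\end{itemize}
\end{theorem}

Appending any $k$-disjunct design with at most $\gamma$ tests per item now gives exact recovery in time $O(k\log n+\ell\gamma)$. The two standard choices yield our main result.

\begin{theorem}\label{thm:main}
There is a design with $O\big(k^2\min\{\log n,(\log_k n)^2\}\big)$ tests and a deterministic decoder such that, for every $\cS$ with $|\cS|\le k$:
\begin{itemize}
\item The decoder outputs $\cS$;
\item The decoding time is $O(k\log n)$.
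\end{itemize}
The design and its tables can be sampled in $\poly(n)$ time, with success probability $1-O(n^{-2})$. Conversely, for any design, a correct decoder reads $\Omega(k\log n)$ outcomes in the worst case.
\end{theorem}

Both theorems are proved in Appendix \ref{app:main}.

\section{A Strongly Explicit Algorithm}\label{sec:explicit}

We remove the randomness and the tables by making three changes:
\begin{itemize}
\item The random placements and the maps $g$ are replaced by the expanders of \cite{GUV09}.
\item The maps $f_i$ are replaced by a Reed--Solomon code, whose distance bounds the overlaps without a table. Similar compositions were used to build explicit selectors in \cite{Ind02,CK05}.
\item The final disjunct design comes from a new code, obtained by splitting the \emph{coordinates} of the code along a tree.
\end{itemize}

\subsection{Description of the Algorithm}\label{sec:tree}

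We describe the new code here and give the other components in Appendix \ref{app:explicit}. Following \cite{KS64}, maps $h_1,\dots,h_N$ from the items to an alphabet of size $q$ define the $Nq$ tests $\{x:h_w(x)=\beta\}$. These tests are $k$-disjunct if any two items agree under fewer than $N/k$ of the maps. We want $N\approx km$ and $q\approx k$.

The right length is easy to obtain with a much larger alphabet. Lemma \ref{lem:wide} gives linear maps $A_v:\F_2^m\to\F_2^B$, with $B=O(\log^2 k)$, such that any two items agree under only $O(m)$ of them. Ordinary concatenation would reduce the alphabet to size about $k$, but would multiply the length by about $k$. We instead use a short inner code at every node of a tree.

Let $R$ be a power of two. Consider a forest with $M$ roots and depth $L$, in which the children of each internal node are labeled by the elements of $\F_R$. Assign distinct maps $A_v$ to the nodes $v$ at each depth. Let $P_{v,x}\in\F_R[X]$ be the polynomial of degree less than $B$ whose coefficients are the bits of $A_vx$. The coordinates of the code are the $N=MR^L$ leaves. If the path to a leaf $w$ visits $v_0,\dots,v_{L-1}$ and has edge labels $\alpha_1,\dots,\alpha_L$, we set
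\begin{align}
h_w(x)=\big(P_{v_0,x}(\alpha_1),\,P_{v_1,x}(\alpha_2),\,\dots,\,P_{v_{L-1},x}(\alpha_L)\big)\in\F_R^L. \label{eq:tree}
\end{align}
Each level multiplies the length and the alphabet size by $R$. It multiplies the number of agreements between two items by less than $B$, apart from an additive term of $O(Rm)$. Choosing $B\ll R\ll k$ makes both losses small.

\subsection{Algorithmic Guarantees}

\begin{theorem}\label{thm:explicit}
Let $\kappa=\log_2k$. There is a function $\Lambda(k)=2^{O(\sqrt{\kappa\log(\kappa+1)})}=k^{o(1)}$ and a design with
\begin{align}
T=O\big(k^2\min\{\Lambda(k)\log n,\ (\log_k n)^2\}\big)
\end{align}
tests such that:
\begin{itemize}
\item Each entry of the design is computable deterministically in $\poly(\log n)$ time;
\item A deterministic decoder, using no precomputed data, recovers every $\cS$ with $|\cS|\le k$ in time $k\poly(\log n)$.
\end{itemize}
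\end{theorem}

The proof is given in Appendix \ref{app:explicit}. For example, when $k\le\poly(\log n)$, we obtain $T=k^2(\log n)^{1+o(1)}$, compared with $k^2(\log n)^{2-o(1)}$ for the design of \cite{KS64}.

\section{Algorithms for Noisy and Size-Constrained Tests}

\subsection{Description of the Algorithms}

Both extensions use the freedom to choose $\ell$ in Theorem \ref{thm:reduce}. Under noise, we repeat each test $2e+1$ times and take majority votes, and we offset the repetition by taking $\ell\approx\min\{e+1,k\}$. Under a size constraint, we take $\ell\approx\log n$, so that each item lies in $O(k)$ tests, and we cut each test into pieces of size at most $\rho$. Both designs use the tables of Section \ref{sec:main}.

\subsection{Algorithmic Guarantees}

\begin{theorem}\label{thm:noise}
For every integer $e\ge0$, there is a design with $O(k(k+e)\log n)$ tests and a deterministic decoder that recovers every $\cS$ with $|\cS|\le k$, under any $e$ or fewer flipped outcomes, in time $O(k(e+1)\log n)$. For any design, such a decoder must read $\Omega(k\log n+ke)$ outcomes in the worst case.
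\end{theorem}

\begin{theorem}\label{thm:size}
Fix $\epsilon>0$, and suppose that $k\ge\log_2n$ and $n/\rho\ge\max\{k,n^{\epsilon}\}$. There is a design with $O(kn/\rho)$ tests of size at most $\rho$, and a deterministic decoder that recovers every $\cS$ with $|\cS|\le k$ in time $O(n/\rho+k\log n)$. The implied constants depend only on $\epsilon$. For any design with $\rho$-sized tests, a correct decoder must read $\Omega(n/\rho+k\log n)$ outcomes in the worst case.
\end{theorem}

The proofs are given in Appendix \ref{app:ext}. When $\rho=O\big(\frac{n}{k\log n}\big)$, Theorem \ref{thm:size} attains with zero error the $O(n/\rho)$ decoding time that \cite{PST} obtained with small error.

\section{Conclusion}

We have shown that zero-error group testing has decoding complexity $\Theta(k\log n)$, and that this is attained with the best known number of tests. We have also given a strongly explicit scheme that is near-optimal in both respects. It remains open to (i) attain $O(k\log n)$ decoding time with sublinear storage, (ii) replace $\Lambda(k)$ by a constant, and (iii) reduce the decoding time under adversarial noise to $O(k\log n+ke)$.

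\appendix
\section*{\huge Appendix}

\section{Proofs of Theorems \ref{thm:reduce} and \ref{thm:main} (Optimal Decoding Time)}\label{app:main}

We analyze the two stages separately. We use the fact that $[n]$ has at most $n^j=2^{jm}$ non-empty subsets of size at most $j$.

\subsection{Analysis of the Splitting Stage}

A node is \emph{defective} if it contains a defective item. The following counting argument is of the kind used in \cite{CN20}.

\begin{lemma}\label{lem:split} \textup{(Candidate List)}
With probability at least $1-n^{-k}$, the following holds for every $\cS$ with $|\cS|\le k$: the first stage keeps $O(km)$ nodes, and its output satisfies $\cS\subseteq\cC$ and $|\cC|<K$.
\end{lemma}

\begin{proof}
The case $\cS=\emptyset$ is trivial. Fix a non-empty $\cS$ and condition on the placements of the defective nodes. Every defective node is kept, and there are at most $2km+1$ of them. Each level has at most $k$ positive tests. Hence, the non-defective nodes fall in positive tests independently, each with probability at most $1/32$.

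Call a set $F$ of non-defective nodes \emph{attached} if the parent of each member is either defective or in $F$. The kept non-defective nodes form an attached set. If there are at least $km$ of them, then deleting the deepest ones leaves an attached set of size exactly $km$ whose tests are all positive.

To count attached sets of size $km$, start a queue with the non-defective children of defective nodes. There are at most $km$ of these. For each node taken from the queue, record whether it lies in $F$, and if it does, add its children to the queue. The record has at most $3km$ bits and determines $F$. A union bound over $\cS$ and $F$ therefore gives a failure probability of at most
\begin{align}
2^{km}\cdot2^{3km}\cdot32^{-km}=n^{-k}.
\end{align}
Outside this event, fewer than $km$ non-defective nodes are kept. Each non-defective item in $\cC$ accounts for $m+1$ of them, at levels $m,\dots,2m$. Thus $|\cC\setminus\cS|<k$.
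\end{proof}

\subsection{Analysis of a Single Round}

Fix a scale $u$ and sets $\cV\subseteq\cC\subseteq[n]$ with $|\cC|\le K$ and $u/2<|\cV|\le u$. A round of scale $u$ is \emph{skipped} if $|\cV'|<\frac78|\cV|$. It \emph{fails} if it is not skipped but fewer than $|\cV|/2$ items are certified. Otherwise it \emph{succeeds}. These events depend only on $\cC$, $\cV$, and the maps of the round. Being skipped does not depend on $\cC$.

The \emph{mates} of $x\in\cV'$ are the items $y\in\cC\setminus\{x\}$ with $g(y)=g(x)$. We call $x\in\cV'$ \emph{light} if it has at most $16s$ mates, where $s=K/u$.

\begin{lemma}\label{lem:light} \textup{(Light Items)}
For any map $g$ with $|\cV'|\ge\frac78|\cV|$, at least $\frac34|\cV|$ items are light.
\end{lemma}

\begin{proof}
The members of $\cV'$ have distinct values under $g$, so their sets of mates are disjoint subsets of $\cC$. Hence, at most $K/(16s)=u/16<|\cV|/8$ of them are not light.
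\end{proof}

\begin{lemma}\label{lem:round} \textup{(Probabilities of Unsuccessful Rounds)}
A round is skipped with probability at most $2^{-3|\cV|}$, and fails with probability at most $2^{-6K}$.
\end{lemma}

\begin{proof}
Reveal $g$ on $\cV$ one item at a time. Whatever the earlier values are, an item repeats one of them with probability at most $u/(Cu)=2^{-64}$. The size of $\cV\setminus\cV'$ is at most twice the number of repeats, so a skipped round has more than $|\cV|/16$ repeats. A union bound over the set of repeating items gives probability at most $2^{|\cV|}\cdot2^{-4|\cV|}$.

For the second claim, condition on a map $g$ for which the round is not skipped. Let $x$ be light. There are at most $16s^2$ events $f_i(y)=f_i(x)$ with $i\in[s]$ and $y$ a mate of $x$. They are independent, and each has probability $1/(Cs)$. If $x$ is not certified, then at least $s$ of them occur. This has probability at most
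\begin{align}
\binom{16s^2}{s}(Cs)^{-s}\le(48/C)^s\le2^{-58s}.
\end{align}
Distinct light items are certified independently, since the corresponding events involve disjoint sets of items. By Lemma \ref{lem:light}, a failure requires more than $|\cV|/4>u/8$ light items that are not certified. Since $su=K$, its probability is at most $2^u\cdot2^{-58su/8}\le2^{-6K}$.
\end{proof}

\subsection{Analysis Across Scales}

The set $\cV$ at a given scale depends on $\cS$ and on the earlier rounds, so we take a union bound over all possibilities. A \emph{history} is a nested sequence $\cC=\cV_K\supseteq\cV_{K/2}\supseteq\dots\supseteq\cV_{2\ell}$ with $1\le|\cC|\le K$. A scale $u$ is \emph{active} in this history if $u/2<|\cV_u|\le u$.

\begin{lemma}\label{lem:all} \textup{(Total Number of Unsuccessful Rounds)}
With probability at least $1-2n^{-6}-n^{-2K}$, both of the following hold:
\begin{itemize}
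\item[(a)] For every scale $u$ and every $\cV$ with $u/2<|\cV|\le u$, fewer than $2m$ rounds of scale $u$ are skipped.
\item[(b)] For every history, the number of rounds that fail for $(\cC,\cV_u)$, summed over all active scales $u$, is less than $m$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), we have $|\cV|\ge2$, and $|\cV|$ determines $u$. The rounds are independent, so by Lemma \ref{lem:round} and a union bound over $\cV$ and over subsets of the $4m$ rounds, (a) is violated with probability at most
\begin{align}
\sum_{v\ge2}2^{mv}\cdot2^{4m}\cdot2^{-3v\cdot2m}\le2n^{-6}.
\end{align}

For (b), there are at most $\log_2K$ scales. A history is determined by $\cC$ and by the last scale at which each member of $\cC$ is present. Hence, there are at most $n^K(\log_2K)^K\le2^{2Km}$ histories. There are at most $4m\log_2K\le2Km$ rounds in total, and so at most $2^{2Km}$ sets of rounds. For a fixed history, $m$ given rounds at active scales all fail with probability at most $2^{-6Km}$. The union bound gives $2^{-2Km}=n^{-2K}$.
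\end{proof}

\subsection{Correctness, Number of Tests, and Decoding Time}

We now prove Theorem \ref{thm:reduce}. Assume the conclusions of Lemmas \ref{lem:split} and \ref{lem:all}, which hold together with probability $1-O(n^{-2})$.
\begin{itemize}
\item \textbf{Termination:} We claim that $|\cV|\le u$ when scale $u$ begins. This holds for $u=K$. If $|\cV|>u/2$, then $\cV$ stays fixed until a round succeeds. The sets seen so far, padded with empty sets, form a history. By Lemma \ref{lem:all}, fewer than $3m$ of the $4m$ rounds are unsuccessful. Some round therefore succeeds and leaves $|\cV|\le u/2$. At the end, $|\cV|\le\ell$.
\item \textbf{Correctness:} An item $x$ lies in exactly $s$ tests of a round, and shares them only with items having the same value under $g$. If $x$ is certified, then one of these tests contains no other member of $\cC\supseteq\cS$. Hence, $x\in\cS$ if and only if all $s$ tests are positive.
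\item \textbf{Number of tests:} The total is
\begin{align}
64km+\sum_u4m\cdot\frac Ku\cdot Cu\cdot\frac{CK}{u}=O\Big(\frac{k^2m}{\ell}\Big).
\end{align}
\item \textbf{Storage:} The first stage takes $O(nm)$ words. Each of the $O(m^2)$ rounds takes $O(nK+n^2)=O(n^2)$ words.
\item \textbf{Decoding time:} The first stage takes $O(km)$ time. Using an array of length $Cu$, we find $\cV'$ in $O(u)$ time, so the skipped rounds cost $\sum_uO(mu)=O(km)$ in total. In any other round, each $y\in\cC$ is a mate of at most one item, so one pass through $\cC$ computes all the overlap sums. At most $us=K$ outcomes are then read. Such a round therefore takes $O(k)$ time. Fewer than $m$ rounds fail and at most $\log_2K$ succeed, so these rounds also cost $O(km)$ in total.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:main}}

We append a $k$-disjunct design with at most $\gamma$ tests per item, and decide each of the at most $\ell$ remaining items by reading all of its tests. The design of \cite{PR11} has $O(k^2m)$ tests and $\gamma=O(km)$. Taking $\ell=1$ gives $O(k^2m)$ tests and $O(km)$ time.

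For the other bound, we recall the design of \cite{KS64}. Take an integer $d$ and a field $\F_Q$ with $Q\ge kd$ and $Q^d\ge n$. Assign distinct polynomials $p_x$ of degree less than $d$ to the items. For each of $kd$ points $\alpha\in\F_Q$ and each $\beta\in\F_Q$, form the test $\{x:p_x(\alpha)=\beta\}$. Two items share fewer than $d$ tests, so these $kdQ$ tests are $k$-disjunct, with $\gamma=kd$.

Now choose $d=\lceil\log_kn\rceil$, a power of two $Q\in[kd,2kd)$, and $\ell=\Theta(\log k)$. The number of tests is $O(k^2d^2+k^2m/\ell)=O(k^2d^2)$, and $\ell\gamma=O(km)$. We use whichever of the two designs is smaller.

For the converse, a decoder that reads at most $t$ outcomes has at most $2^t$ possible outputs. Hence, $t\ge\log_2\binom nk\ge k\log_2\frac nk\ge km/2$. \qed

\section{Proof of Theorem \ref{thm:explicit} (Strongly Explicit Design)}\label{app:explicit}

We use the following known results, along with the fact that $\F_{2^r}$ can be constructed deterministically in $\poly(r)$ time.
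\begin{itemize}
\item[(F1)] There is a constant $\delta>0$ such that, for each $m$, some linear map $E:\F_2^m\to\F_2^{m'}$ with $m'=O(m)$ is computable in $\poly(m)$ time and sends each nonzero vector to a vector of weight at least $\delta m'$ \cite{Jus72}.
\item[(F2)] For each perfect square $N$, the Margulis graph on $N$ vertices is an undirected $8$-regular multigraph given by eight permutations computable in $\poly(\log N)$ time. Its nontrivial eigenvalues have absolute value at most $8\lambda$, where $\lambda=5\sqrt2/8$ \cite[Sec.~8]{HLW06}. Hence, any set $U$ of at most $N/2$ vertices has at least $4(1-\lambda)|U|\ge0.46|U|$ outgoing edges. Moreover, a random walk with $t$ vertices and a uniform start stays in a set of density at most $1-\eta$ with probability at most $(1-(1-\lambda)\eta)^t$ \cite[Sec.~4.2]{Vad12}.
\item[(F3)] For $2\le u\le n$, there is a map $\Gamma_u:[n]\times[D_u]\to[G_u]$, computable in $\poly(m)$ time, with $D_u=O(m^6)$ and $G_u\le D_u^2u^{3/2}$, such that $|\Gamma_u(U\times[D_u])|\ge\frac{15}{16}D_u|U|$ whenever $|U|\le u$. This is the expander of \cite{GUV09} with parameters $\alpha=1/2$ and $\varepsilon=1/16$.
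\end{itemize}

\subsection{Analysis of the Code}

The first lemma combines expander walks with the symbol redistribution idea of \cite{AEL95}.

\begin{lemma}\label{lem:wide} \textup{(A Code with Long Symbols)}
There is an absolute integer constant $c\ge1$ with the following property. For all integers $m,b\ge1$, there are $2^bm$ linear maps $A_v:\F_2^m\to\F_2^{cb^2}$, each computable in $\poly(m,b)$ time, such that every $z\ne0$ has $A_vz=0$ for at most $cm$ indices $v$.
\end{lemma}

\begin{proof}
Choose $t=O(b)$ with $(1-(1-\lambda)\delta/2)^t\le2^{-b}$. Let $n_0$ be the largest power of $4$ that is at most $\max\{1,m/8^t\}$. Pad $E(z)$ with zeros and cut it into $n_0$ blocks of $m_0=\lceil m'/n_0\rceil$ bits, so that $n_0m_0\le2m'$. Regard block $a$ as a polynomial $p_a$ of degree less than $m_0$ with coefficients in $\F_2$. If $z\ne0$, then at least $\delta m'/m_0\ge\delta n_0/2$ blocks are nonzero.

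Identify the blocks with the vertices of the Margulis graph. A starting block $a$ and a label sequence $\sigma\in[8]^{t-1}$ define a walk $a_1=a,a_2,\dots,a_t$. Let $J=\lceil2^bm/(n_08^{t-1})\rceil$. Choose distinct points $\xi_{i,\sigma,j}$ in a binary field, for $i\in[t]$, $\sigma\in[8]^{t-1}$, and $j\in[J]$. Since $n_0\ge m/(4\cdot8^t)$, a field of size $2^{O(b)}$ suffices. For $v=(a,\sigma,j)$, set
\begin{align}
A_vz=\big(p_{a_1}(\xi_{1,\sigma,j}),\dots,p_{a_t}(\xi_{t,\sigma,j})\big).
\end{align}
This is $\F_2$-linear in $z$ and has $O(b^2)$ bits. There are $n_08^{t-1}J\ge2^bm$ indices, and we discard any surplus.

Let $z\ne0$. We count the indices with $A_vz=0$ in two classes.
\begin{itemize}
\item Suppose that the walk visits only zero blocks. This is impossible if $n_0=1$. If $n_0>1$, then $n_08^{t-1}\le m$, so there are at most $2^{b+1}m$ indices in all. By (F2), at most $2m$ of them are in this class.
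\item Suppose that some $p_{a_i}$ is nonzero, so that $\xi_{i,\sigma,j}$ is one of its fewer than $m_0$ roots. The root determines $(i,\sigma,j)$. Together with $a_i$, it also determines $a$, because each label acts as a permutation. This class therefore has at most $n_0m_0\le2m'$ indices.
\end{itemize}
The total is $O(m)$, as required.
\end{proof}

\begin{lemma}\label{lem:tree} \textup{(A Code with Short Symbols)}
Let $\mu=\log_2(\kappa+1)$. The parameters in \eqref{eq:tree} can be chosen so that $N$ is a perfect square, the alphabet size $q=R^L$ and the length $N$ satisfy
\begin{align}
k\le q\le k\,2^{O(\sqrt{\kappa\mu})},\qquad N\le km\,2^{O(\sqrt{\kappa\mu})},
\end{align}
and any two distinct items agree under at most $N/(20k)$ of the maps $h_w$. Each $h_w$ is $\F_2$-linear and computable in $\poly(m)$ time.
\end{lemma}

\begin{proof}
Take $R=2^r$ with $r$ even, and let $M=R\lceil\sqrt m\rceil^2$. Then $Rm\le M\le4Rm$, and $N=MR^L$ is a square. Apply Lemma \ref{lem:wide} with $b=(L+1)r+2$, and set $B=cb^2$. Since $N\le2^bm$, there are enough maps for the nodes at each depth.

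By linearity, it suffices to count the leaves with $h_w(z)=0$ for a fixed $z\ne0$. The first $t$ entries of $h_w(z)$ depend only on the ancestor of $w$ at depth $t$. Let $Z_t$ be the number of depth-$t$ nodes for which these $t$ entries vanish, so that $Z_0=M$.

Consider a node $v$ counted by $Z_t$. Its child with label $\alpha$ is counted by $Z_{t+1}$ exactly when $P_{v,z}(\alpha)=0$. If $A_vz\ne0$, there are at most $B-1$ such children. At most $cm$ nodes at depth $t$ have $A_vz=0$, and each has $R$ children. Therefore
\begin{align}
Z_{t+1}\le(B-1)Z_t+cmR\le(B-1)Z_t+cM.
\end{align}
Induction gives $Z_t\le cMB^t$, and hence
\begin{align}
Z_L/N\le c\,(B/R)^L. \label{eq:agree}
\end{align}

It remains to choose $L$ and $r$. Note that $1\le\mu\le\kappa$. Let $L=\lceil\sqrt{\kappa/\mu}\,\rceil$, so that $\kappa/L\le\sqrt{\kappa\mu}$ and $L\mu\le2\sqrt{\kappa\mu}\le2\kappa$. Fix a constant $c'$ with $c'\ge2+\log_2(20c^2(4c'+12)^2)$, and let $r$ be the least even integer that is at least $\kappa/L+c'\mu$. Then $r\le\kappa/L+(c'+2)\mu$, and so $b\le(4c'+12)\kappa$. It follows that
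\begin{align}
\log_2B\le2\mu+\log_2\big(c(4c'+12)^2\big),\qquad r-\log_2B\ge\frac{\kappa}{L}+\log_2(20c).
\end{align}
The right side of \eqref{eq:agree} is thus at most $1/(20k)$. Finally, $r=O(\sqrt{\kappa\mu})$ and $\kappa\le Lr\le\kappa+O(\sqrt{\kappa\mu})$, which gives the bounds on $q$ and $N$. Evaluating $h_w$ involves $L$ of the maps $A_v$, with $b=O(m)$, and so takes $\poly(m)$ time.
\end{proof}

In particular, the tests $\{x:h_w(x)=\beta\}$ form a $k$-disjunct design with $Nq$ tests and $N$ tests per item. We choose $\Lambda(k)=2^{O(\sqrt{\kappa\mu})}$ large enough that $16Nq\log_2q\le k^2m\Lambda(k)$.

\subsection{Decoding when $k<m^{42}$}

In this case, any running time of the form $\poly(k,m)$ is $\poly(m)$. We link the coordinates along an expander, as in \cite{GLPS17,LNNT16}.

Identify the leaves with the vertices of the Margulis graph. Let $\pi_w(x)$ be the string of $8\log_2q$ bits listing $h_{w'}(x)$ for the eight neighbors $w'$ of $w$. Call $\{x:h_w(x)=\beta\}$ the \emph{bucket} $(w,\beta)$. For each bucket and each bit position, form two tests, containing the items of the bucket for which that bit of $\pi_w(x)$ is $0$ and $1$, respectively. This uses $16Nq\log_2q$ tests.

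A bucket is \emph{readable} if exactly one test in each of its pairs is positive. A readable bucket contains a defective item. All of its defective items have the same string $\pi_w$, and the outcomes reveal that string.

From each readable bucket $(w,\beta)$, the decoder builds a partial assignment $\phi$, starting with $\phi(w)=\beta$. Whenever a bucket $(w',\phi(w'))$ is readable, it uses the revealed string to extend $\phi$ to the neighbors of $w'$. If $\phi$ ends up defined on more than $N/2$ leaves, it solves the linear system $h_{w'}(x)=\phi(w')$ over those leaves and adds the solution to its output.

\emph{Every output is defective.} Let $x$ be a defective item in the starting bucket. By induction, $\phi(w')=h_{w'}(x)$ wherever $\phi$ is defined. If $\phi$ is defined on more than $N/2$ leaves, then $x$ is the only solution, by Lemma \ref{lem:tree}.

\emph{Every defective is output.} Fix $x\in\cS$, and call $w$ \emph{good} if no other defective lies in the bucket $(w,h_w(x))$. Such a bucket is readable. By Lemma \ref{lem:tree}, at most $N/20$ leaves are not good. Suppose that every component of the graph induced on the good leaves had at most $N/2$ vertices. By (F2), at least $0.46\cdot0.95N>0.4N$ edges would join good leaves to the remaining leaves. This is impossible, since the remaining leaves meet at most $8N/20=0.4N$ edges. Hence, some component has more than $N/2$ vertices. Starting from the bucket of $x$ at any leaf of this component, the decoder outputs $x$.

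\subsection{Decoding when $k\ge m^{42}$}

Let $\ell\le k$ be the power of two in $[m^{42},2m^{42})$. We give explicit versions of the stages of Section \ref{sec:main}.

\emph{Splitting stage.} For each level $l=1,\dots,m$, regard an $l$-bit prefix as an element of $[n]$ by padding it with zeros. Form $G_K$ tests, and place the node with prefix $p$ in the tests $\Gamma_K(p,j)$ for $j\in[D_K]$. Keep a node if its parent is kept and all of its tests are positive.

At most $kD_K$ tests at a level are positive, whereas by (F3) any $K$ nodes occupy at least $\frac{15}{8}kD_K$ tests. Hence, fewer than $K$ nodes are kept at each level. We obtain a list $\cC\supseteq\cS$ with $|\cC|<K$ in time $k\poly(m)$. The number of tests is $O(m^{13}k^{3/2})=O(k^2)$.

\emph{Halving stage.} At scale $u\in\{K,K/2,\dots,2\ell\}$, let $s=K/u$, and let $Q$ be the power of two in $[16sm,32sm)$. Let $p_x\in\F_Q[X]$ be the polynomial of degree less than $m$ whose coefficients are the bits of $x$. For all $j\in[D_u]$, $a\in[G_u]$, and $\alpha,\beta\in\F_Q$, form the test
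\begin{align}
\{x:\Gamma_u(x,j)=a,\ p_x(\alpha)=\beta\}.
\end{align}
The number of tests over all scales is $\sum_uO(m^{20}k^2/\sqrt u)=O(k^2)$.

The decoder passes over scale $u$ if $|\cV|\le u/2$. Suppose instead that $u/2<|\cV|\le u$. By (F3) and averaging, some $j$ satisfies $|\Gamma_u(\cV\times\{j\})|\ge\frac{15}{16}|\cV|$. The decoder finds such a $j$ by trying all of them. For $g=\Gamma_u(\cdot,j)$, at most $|\cV|/16$ items of $\cV$ repeat an earlier value, so $|\cV'|\ge\frac78|\cV|$. By Lemma \ref{lem:light}, at least $\frac34|\cV|$ items are light. The decoder finds them by sorting $\cC$ according to $g$.

A light item lies in $Q\ge16sm$ tests with index $j$, and shares fewer than $m$ of these with each of its at most $16s$ mates. One of them therefore contains no other candidate, and the item is defective if and only if all $Q$ are positive. The decoder decides the light items in this way and removes them, leaving $|\cV|\le u/2$. Since $uQ=O(km)$, each scale takes time $k\poly(m)$.

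\emph{Final stage.} We append the smaller of two $k$-disjunct designs: the one from Lemma \ref{lem:tree}, and the Kautz--Singleton design from Appendix \ref{app:main}. In either case, each item lies in $O(km^2)$ tests. Indeed, if the first is smaller, then $Nq=O(k^2m^2)$, and $q\ge k$. The at most $\ell=\poly(m)$ remaining items are therefore decided in time $k\poly(m)$.

\subsection{Number of Tests, Explicitness, and Decoding Time}

\begin{itemize}
\item \textbf{Number of tests:} For $k\ge m^{42}$, the first two stages use $O(k^2)$ tests, and the final stage meets the stated bound. For $k<m^{42}$, we use at most $k^2m\Lambda(k)$ tests. This is also $O(k^2(\log_kn)^2)$, since $\Lambda(k)\kappa^2=O(k^{1/42})=O(m)$.
\item \textbf{Explicitness:} Membership of an item in a test is decided by $O(1)$ evaluations of a map $h_w$, a map $\Gamma_u$, or a polynomial $p_x$. This takes $\poly(m)$ time.
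\item \textbf{Decoding time:} In both cases, the decoder is deterministic, evaluates these maps as needed, and takes time $k\poly(m)$. \qed
\end{itemize}

\section{Proofs of Theorems \ref{thm:noise} and \ref{thm:size} (Noise and Size Constraints)}\label{app:ext}

\subsection{Adversarial Noise}

Let $\ell$ be the largest power of two that is at most $\min\{e+1,k\}$. Take a design satisfying Theorem \ref{thm:reduce}, and repeat each test $2e+1$ times. A majority vote recovers any noiseless outcome. Hence, we obtain $(\cD,\cV)$ in time $O(k(e+1)m)$, using $O((e+1)k^2m/\ell)=O(k(k+e)m)$ tests.

For the remaining items, form $\gamma=2(k+2)m+4e+2$ batches of $8k$ tests, and place each item in one random test of each batch. Fix an item $x$ and $k$ other items. In each batch, the test of $x$ contains one of the others with probability at most $1/8$. This happens in at least $\gamma/2$ batches with probability at most $2^{\gamma}8^{-\gamma/2}\le n^{-(k+2)}$. By a union bound over at most $n^{k+1}$ choices, we can fix placements for which it never does.

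Every non-defective item then has more than $2e$ tests that are negative before noise, and hence more than $e$ after noise. A defective item has at most $e$ negative tests after noise. Counting negative tests thus decides all of $\cV$ in time $O(\ell\gamma)=O(k(e+1)m)$, using $8k\gamma=O(k^2m+ke)$ further tests.

For the lower bound, run a correct decoder on a set $\cS$ of size $k$ with no noise. For $x\in\cS$, let $Q_x$ be the set of tests that the decoder reads and in which $x$ is the only defective. If $|Q_x|\le e$, then the defective set $\cS\setminus\{x\}$, with the outcomes in $Q_x$ flipped, produces the same run. This contradicts correctness. The sets $Q_x$ are disjoint, so at least $k(e+1)$ outcomes are read. The $\Omega(k\log n)$ bound follows from Theorem \ref{thm:main}. \qed

\subsection{Size-Constrained Tests}

Take a design satisfying Theorem \ref{thm:reduce} with $\ell\in(m/2,m]$, which is allowed since $m\le k$. It has $O(k^2)$ tests, and each item lies in $2m+\sum_u4mK/u=O(k)$ of them. Append the Kautz--Singleton design with $d=\lceil1/\epsilon\rceil$ and a power of two $Q\in[dn/\rho,2dn/\rho)$. Our assumptions give $Q\ge kd$ and $Q^d\ge n$. We now have $O(kn/\rho)$ tests, with $O(k)$ tests per item.

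Let $l_0=\log_2(n/\rho)$, so that the nodes at level $l_0$ have $\rho$ items. Replace the tests at levels $1,\dots,l_0$ by one test for each node at level $l_0$. Cut every other test into pieces of size $\rho$, with at most one smaller piece. In the splitting stage, do this without cutting any node, which is possible because the node sizes divide $\rho$. The sizes of all tests sum to $O(kn)$, so there are $O(kn/\rho)$ pieces in total.

The decoder reads the $n/\rho$ tests at level $l_0$ and keeps exactly the defective nodes. It then proceeds as before, except that whenever it needs a test of a node or item, it reads the piece containing that node or item. The index of this piece is stored with the design.

A positive piece implies that the original test would be positive. Hence, the nodes kept are a subset of those kept with the original design, and they include all defective nodes. Lemma \ref{lem:all} holds for every candidate list, so it still applies. A test that separates an item from the other candidates continues to do so after cutting, so all decisions remain correct. The total time is $O(n/\rho+km+\ell kd)=O(n/\rho+km)$.

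For the lower bound, take $\cS=\emptyset$. Every item $x$ must lie in some test that is read, since otherwise $\cS=\{x\}$ would produce the same run. Hence, at least $n/\rho$ outcomes are read. The $\Omega(k\log n)$ bound again follows from Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{Ald19} M.~Aldridge, O.~Johnson, and J.~Scarlett, ``Group testing: An information theory perspective,'' \emph{Found. Trends Commun. Inf. Theory}, vol.~15, 2019.

\bibitem{AEL95} N.~Alon, J.~Edmonds, and M.~Luby, ``Linear time erasure codes with nearly optimal recovery,'' in \emph{FOCS}, 1995.

\bibitem{Che13} M.~Cheraghchi, ``Improved constructions for non-adaptive threshold group testing,'' \emph{Algorithmica}, vol.~67, 2013.

\bibitem{CN20} M.~Cheraghchi and V.~Nakos, ``Combinatorial group testing and sparse recovery schemes with near-optimal decoding time,'' in \emph{FOCS}, 2020. arXiv:2006.08420.

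\bibitem{CK05} B.~S. Chlebus and D.~R. Kowalski, ``Almost optimal explicit selectors,'' in \emph{FCT}, 2005.

\bibitem{CC26} G.~Cohen and I.~Cohen, ``Wide replacement products meet Gray codes: Toward optimal small-bias sets,'' in \emph{CCC}, 2026.

\bibitem{DGV05} A.~De~Bonis, L.~Gasieniec, and U.~Vaccaro, ``Optimal two-stage algorithms for group testing problems,'' \emph{SIAM J. Comput.}, vol.~34, 2005.

\bibitem{DR82} A.~G. D'yachkov and V.~V. Rykov, ``Bounds on the length of disjunctive codes,'' \emph{Probl. Peredachi Inf.}, vol.~18, 1982.

\bibitem{GLPS17} A.~C. Gilbert, Y.~Li, E.~Porat, and M.~J. Strauss, ``For-all sparse recovery in near-optimal time,'' \emph{ACM Trans. Algorithms}, vol.~13, 2017.

\bibitem{GSTV07} A.~C. Gilbert, M.~J. Strauss, J.~A. Tropp, and R.~Vershynin, ``One sketch for all: Fast algorithms for compressed sensing,'' in \emph{STOC}, 2007.

\bibitem{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol.~56, 2009.

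\bibitem{GW23} V.~Guruswami and H.-P. Wang, ``Nonadaptive noise-resilient group testing with order-optimal tests and fast-and-reliable decoding,'' arXiv:2311.08283, 2023.

\bibitem{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson, ``Expander graphs and their applications,'' \emph{Bull. Amer. Math. Soc.}, vol.~43, 2006.

\bibitem{HMZ26} J.-T. Hsieh, S.~Mohanty, and R.~Y. Zhang, ``Explicit almost-optimal $\varepsilon$-balanced codes via free expander walks,'' arXiv:2601.12606, 2026.

\bibitem{IKO20} H.~A. Inan, P.~Kairouz, and A.~\"Ozg\"ur, ``Sparse combinatorial group testing,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, 2020.

\bibitem{Ind02} P.~Indyk, ``Explicit constructions of selectors and related combinatorial structures, with applications,'' in \emph{SODA}, 2002.

\bibitem{INR10} P.~Indyk, H.~Q. Ngo, and A.~Rudra, ``Efficiently decodable non-adaptive group testing,'' in \emph{SODA}, 2010.

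\bibitem{Jus72} J.~Justesen, ``A class of constructive asymptotically good algebraic codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~18, 1972.

\bibitem{KS64} W.~H. Kautz and R.~C. Singleton, ``Nonrandom binary superimposed codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~10, 1964.

\bibitem{LNNT16} K.~G. Larsen, J.~Nelson, H.~L. Nguyen, and M.~Thorup, ``Heavy hitters via cluster-preserving clustering,'' in \emph{FOCS}, 2016.

\bibitem{LM24} X.~Li and A.~Mazumdar, ``Noisy nonadaptive group testing with binary splitting: New test design and improvement on Price-Scarlett-Tan's scheme,'' arXiv:2410.14566, 2024.

\bibitem{NPR11} H.~Q. Ngo, E.~Porat, and A.~Rudra, ``Efficiently decodable error-correcting list disjunct matrices and applications,'' in \emph{ICALP}, 2011.

\bibitem{PR11} E.~Porat and A.~Rothschild, ``Explicit nonadaptive combinatorial group testing schemes,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, 2011.

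\bibitem{PS20} E.~Price and J.~Scarlett, ``A fast binary splitting approach to non-adaptive group testing,'' in \emph{RANDOM}, 2020.

\bibitem{PST} E.~Price, J.~Scarlett, and N.~Tan, ``Fast splitting algorithms for sparsity-constrained and noisy group testing,'' arXiv:2106.00308, 2021.

\bibitem{Rus94} M.~Ruszink\'o, ``On the upper bound of the size of the $r$-cover-free families,'' \emph{J. Combin. Theory Ser. A}, vol.~66, 1994.

\bibitem{TS17} A.~Ta-Shma, ``Explicit, almost optimal, epsilon-balanced codes,'' in \emph{STOC}, 2017.

\bibitem{TrS26} T.-K. Tran and J.~Scarlett, ``Improved constants in the Kautz--Singleton construction for probabilistic group testing,'' arXiv:2611.25468, 2026.

\bibitem{Vad12} S.~Vadhan, ``Pseudorandomness,'' \emph{Found. Trends Theor. Comput. Sci.}, vol.~7, 2012.

\bibitem{WGG24} H.-P. Wang, R.~Gabrys, and V.~Guruswami, ``Quickly-decodable group testing with fewer tests: Price-Scarlett and Cheraghchi-Nakos's nonadaptive splitting with explicit scalars,'' arXiv:2405.16370, 2024.

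\end{thebibliography}

\end{document}
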